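\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\db}{\bar\partial}
\newcommand{\pd}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{sp}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\pu}{^{\mathrm p}}
\newcommand{\mi}{^{\mathrm m}}

\title[Neighborhoods of embedded complex tori]{On the optimal small divisor condition for neighborhoods of embedded complex tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
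We determine the flat line bundles $L$ on a complex torus of any dimension for which every neighborhood with normal bundle $L$ is linearizable. If the powers of $L$ are dense in a finite union of circles or of elliptic curves in the Picard variety, the answer is the Brjuno condition. For every other non-torsion $L$ it is a strictly weaker condition: the small divisors decay at most exponentially. The same criterion holds in any codimension $d$ for $L\oplus L_2\oplus\dots\oplus L_d$, with $L$ arbitrary and almost all $L_2,\dots,L_d$.
\end{abstract}

\maketitle

\section{Introduction}

Call a vector bundle $N$ on a complex torus $C$ \emph{rigid} if, for every embedding of $C$ in a complex manifold $M$ with normal bundle $N$, the germ $(M,C)$ is \emph{linearizable}, that is, biholomorphic to the germ of $N$ along its zero section. For $L\in\Pic^0(C)$, put
$$\omega_L(q)=\min_{1\le k\le q}\dist(L^k,\mathcal O_C).$$
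The closure of $\{L^k\colon k\in\Z\}$ is a real Lie subgroup of $\Pic^0(C)$. Let $\spn L$ be the dimension of the complex span of its tangent space. We prove the following.

\begin{thm}\label{main}
Let $C$ be an $n$-dimensional complex torus and let $L\in \Pic^0(C)$. Then $L$ is rigid if and only if one of the following holds:
\begin{itemize}
\item[(a)] $\spn L=1$ and $\sum_{k}2^{-k}\log\big(1/\omega_L(2^k)\big)<\infty$;
\item[(b)] $\spn L\ge2$ and $\sup_q\, q^{-1}\log\big(1/\omega_L(q)\big)<\infty$.
\end{itemize}
Moreover, for each $d\ge2$ and almost every $(L_2,\dots,L_d)\in\Pic^0(C)^{d-1}$, the bundle $L\oplus L_2\oplus\dots\oplus L_d$ is rigid if and only if {\rm(a)} or {\rm(b)} holds.
\end{thm}

The set of full measure is explicit (Definition~\ref{reldio}). One has $\spn L=0$ exactly when $L$ is torsion, and $\spn L=1$ exactly when the identity component of the closure is a circle or an elliptic curve. The main point is case (b), which is the general case when $n\ge2$. There the Brjuno condition of (a) is not the threshold. On every torus of dimension at least two, and in every codimension, we obtain rigid bundles that violate it (Example~\ref{ex1}).

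We also show that the Brjuno condition suffices for an arbitrary sum of flat line bundles (Proposition~\ref{brjuno}). We do not obtain the exact condition for every such sum when $d\geq2$. Example~\ref{ex2} shows that the obvious extension of (b) is false.

Here is the plan of the proof. In section two a neighborhood is encoded by $n$ commuting vector fields, whose Taylor--Fourier terms have a degree $k$ and a frequency $\xi\in\C^n$. The numbers $|\xi|$ are the small divisors. In section three we remove all terms outside a cone $|\xi|\le 2^{-j}k$. Each halving of the cone costs some radius, and the total cost is the Brjuno sum.

That sum can diverge only through long runs of indices $j$ governed by a single near-resonance. In section four we prove an alternative for each such run. Either it can be crossed at a much smaller cost, or one resonant monomial dominates the nonlinearity at some radius. In the second case that monomial replaces the small divisors in the linearized equation. Commutativity then forces all frequencies onto one complex line, which carries no small divisors if $\spn L\ge2$. Section five contains the non-linearizable examples.

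Let us compare with earlier results. Under a Diophantine condition, rigidity was proved by Arnol'd~\cite{Ar} for elliptic curves in surfaces, by Il'yashenko--Pyartli~\cite{IP} for products of elliptic curves, and by Gong--Stolovitch~\cite{GS} for all tori. The last theorem is our starting point, and it is contained in Proposition~\ref{brjuno}. Diophantine theorems for related manifolds are in \cite{SW,Wu}. A sufficient condition of Brjuno type, stated through norms of solution operators, is given in \cite{GS0}, and Ogawa~\cite{Og} deduced from it that (a) suffices when $n=d=1$. Loray--Thom--Touzet~\cite{LTT} discuss non-Brjuno examples with cyclic holonomy on elliptic curves and raise the question of the optimal condition. See \cite{FT} for non-linearizable curves in rational surfaces.

Several ideas are borrowed. Elimination outside a cone comes from renormalization in KAM theory \cite{Ko,KLM}. The alternative of section four was suggested by P\'erez-Marco's theorem~\cite{PM} that germs without small cycles are linearizable beyond the Brjuno condition; see \cite{Bi} for commuting germs. The dominant monomial is found as in Wiman--Valiron theory. For necessity we adapt Arnol'd's divergent examples, Yoccoz's gluing construction~\cite{Yo}, and the use of polynomial dependence on parameters as in \cite{PM2}.

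\section{Neighborhoods and commuting vector fields}

\subsection{Modes, fields and forms}
Write $C=\C^n/\Lambda$. We treat $\zeta=\bar z$ as an independent variable and put
$$\db_l=\pd/\pd\zeta_l,\qquad e_\xi=\exp(\xi\cdot\zeta-\bar\xi\cdot z),\quad \xi\in\C^n .$$
Thus $|e_\xi|\le e^{|\xi||\zeta-\bar z|}$. Let $\Lambda^*$ be the lattice of those $\xi$ with $e_\xi(\lambda,\bar\lambda)=1$ for all $\lambda\in\Lambda$. Then $\Pic^0(C)=\C^n/\Lambda^*$.

Let $N=L_1\oplus\dots\oplus L_d$, where $L_1=L$ and $L_\mu$ is represented by $\alpha_\mu\in\C^n$. The group $\Lambda$ acts by
$$(z,\zeta,v_\mu)\mapsto\big(z+\lambda,\ \zeta+\bar\lambda,\ e_{-\alpha_\mu}(\lambda,\bar\lambda)v_\mu\big),$$
and $N$ is the quotient of $\{\zeta=\bar z\}$. We write $v=(x,y)$ with $x=v_1$ and $y=(y_2,\dots,y_d)$. When $d=1$ there is no $y$.

A \emph{monomial} is an invariant vector field
$$e_\xi v^Q\,b\cdot\pd_z\quad(\text{horizontal})\qquad\text{or}\qquad b\,e_\xi v^Qv_\mu\pd_{v_\mu}\quad(\text{vertical})$$
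that is holomorphic in $v$, with $b$ constant, $Q\in\Z^d$, $\xi\in\sum Q_\mu\alpha_\mu+\Lambda^*$ and $\sum Q_\mu\ge1$. Its \emph{mode} is $\gamma=(Q,\xi)$ and its \emph{frequency} is $\xi$. For a mode $\gamma$ we always write
$$k=Q_1+\dots+Q_d\ge1,\qquad k'=Q_2+\dots+Q_d\ge-1,\qquad|\gamma|=\max(2k,|\xi|),$$
and we call $k$ its \emph{degree}. A set of modes is \emph{closed} if it consists of the modes lying in some subsemigroup of $\Z^d\times\C^n$.

A \emph{field} is a series of monomials, and a \emph{form} is an expression $\phi=\sum d\zeta_l\otimes\phi_l$ with fields $\phi_l$. They are \emph{convergent} if they are holomorphic near $\{\zeta=\bar z,\ v=0\}$. A form is \emph{integrable} if the $n$ vector fields $\db_l+\phi_l$ commute, that is,
\begin{equation}\label{int}
\db\phi_l+[\phi,\phi_l]=\db_l\phi,\qquad 1\le l\le n.
\end{equation}
A field $h$ defines a map $H=\Id+h$ that fixes $\zeta$. It sends $\db+\psi$ to $\db+\phi$ if and only if
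\begin{equation}\label{conj}
\db h+\psi+Dh\cdot\psi=\phi\circ H,
\end{equation}
where $D$ is the derivative in $(z,v)$. If this holds with $h$ convergent, $\phi$ and $\psi$ are \emph{equivalent}. We say that $N$ is \emph{non-resonant} if no mode has frequency $0$. In that case \eqref{conj} with $\psi=0$ has at most one formal solution $h$.

\begin{lemma}\label{dict}
A convergent integrable form defines a neighborhood of $C$ with normal bundle $N$. This neighborhood is linearizable if and only if the form is equivalent to $0$. If $N$ is non-resonant, every neighborhood with normal bundle $N$ arises in this way.
\end{lemma}

\begin{proof}
By the Frobenius theorem, the fields $\db_l+\phi_l$ have local systems of first integrals $(z+O(|v|),v+O(|v|^2))$. Their restrictions to $\zeta=\bar z$ are the charts of the neighborhood. After composition with an automorphism of the total space of $N$, a linearization induces the identity on $C$ and on $N$. It is then the same thing as a $\Lambda$-equivariant system of such first integrals, that is, as $H^{-1}$ for a convergent solution of \eqref{conj} with $\psi=0$.

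Let $(M,C)$ be given, with $N$ non-resonant. The $L_\mu$ are non-trivial, so $H^1(C,TC\otimes N^*)=0$ and $TM|_C=TC\oplus N$. The diagonal has a Stein neighborhood in $M\times\overline M$ \cite{Gr}, on which the pull-back of $TM$ has a holomorphic connection. The geodesics in the slices $M\times\{\bar p\}$ give maps $\exp_p\colon (T_pM,0)\to M$ that are holomorphic, tangent to the identity, and real analytic in $p$. Restricting them to $N$ identifies a neighborhood of the zero section with a neighborhood of $C$ in $M$. Suitable local holomorphic coordinates of $M$ then have the form $(z+O(|v|),v+O(|v|^2))$ and extend holomorphically in $(z,\zeta,v)$. There is a unique form $\phi$ such that the $\db_l+\phi_l$ annihilate them. The brackets of these fields annihilate the coordinates and $\zeta$, so they vanish.
\end{proof}

\subsection{Norms}
Let $|h_\gamma|$ be the Euclidean norm of the horizontal coefficient of mode $\gamma$ of a field $h$, plus the moduli of its vertical coefficients. For forms we also take the Euclidean norm in the index $l$ in each of these terms. A \emph{weight} is a subadditive real function $W$ on $\Z^d\times\C^n$. Put
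$$\|h\|_W=\sum|h_\gamma|e^{W(\gamma)},\qquad \|h\|'_W=\sum|\gamma||h_\gamma|e^{W(\gamma)}.$$
We omit $W$ when it is $0$. On the supports that occur, our weights satisfy $W\ge c|\xi|-Kk$, so a finite norm implies convergence. Here and below $c$ and $K$ denote small and large positive constants.

Each differentiation of a monomial of mode $\gamma$ along a field produces a factor at most $|\gamma|$, and modes add. With Taylor's formula this gives
\begin{equation}\label{basic}
\|Dh\cdot f\|_W\le\|h\|'_W\|f\|_W,\qquad \|\phi\circ(\Id+h)\|_W\le\|\phi\|_{W+\|h\|_W|\cdot|}.
\end{equation}
Passing to the coordinate $2^{-j}z$ multiplies the frequencies and the vertical coefficients of a form by $2^j$. It leaves the horizontal coefficients of a form unchanged.

\subsection{Arithmetic conditions}
Let $N$ be non-resonant, and let $\omega(q)$ be the least value of $|\xi|$ over the modes of degree at most $q$. For $j\ge0$, let $\Gamma_j$ be the closed set of modes with $|\xi|\le2^{-j}k$, and let $q_j$ be the least degree in $\Gamma_j$. The number of $j$ with $q_j\le q$ is $\log_2^+(1/\omega(q))+O(\log 2q)$. Hence
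\begin{align}
\sum_k2^{-k}\log^+\frac1{\omega(2^k)}<\infty&\iff\sum_j\frac1{q_j}<\infty,\tag{B}\label{B}\\
\sup_q\frac1q\log\frac1{\omega(q)}<\infty&\iff\sup_j\frac j{q_j}<\infty.\tag{E}\label{E}
\end{align}
Since $q_j$ is non-decreasing, \eqref{B} implies \eqref{E}. The same definitions make sense for the modes of any closed set.

A mode is \emph{pure} if $Q_2=\dots=Q_d=0$, and \emph{mixed} otherwise. We split fields and forms accordingly, $\phi=\phi\pu+\phi\mi$.

\begin{defn}\label{reldio}
Let $L$ be non-torsion. We say that $N$ is \emph{Diophantine relative to $L$} if there is $\tau\geq1$ such that every mixed mode satisfies $|\xi|\ge|\gamma|^{-\tau}$ and, if $n\ge2$,
\begin{equation}\label{D}
\dist(\xi,\C\xi_0)\ge(|\gamma|+|\gamma_0|)^{-\tau}
\end{equation}
for every pure mode $\gamma_0$, where $\xi_0$ is the frequency of $\gamma_0$.
\end{defn}

For $d=1$ there is nothing to check. For $d\ge2$ and any non-torsion $L$, the condition holds for almost all $(\alpha_2,\dots,\alpha_d)$. Indeed, in a bounded set each inequality fails on a set whose measure is at most a constant times its right side, and the Borel--Cantelli lemma applies. None of these conditions is affected by a dilation of $z$.

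Let $I_q=\{j\colon q_j=q\}$. We call $q$ \emph{long} if the interval $I_q$ has $|I_q|\ge\sqrt q$ elements.

\begin{lemma}\label{arith}
Let $N$ be Diophantine relative to $L$.
\begin{itemize}
\item[(i)] Let $q$ be long and large, with $I_q=[j_0,j_1]$. There is a pure mode $\gamma_0$ of degree $q$ with $2^{-j_1-1}q<|\xi_0|\le2^{-j_1}q$. If $j\le j_1$ and $\gamma\in\Gamma_j$ is not a multiple of $\gamma_0$, then $k\ge c2^j/q$ when $\gamma$ is pure, and $k\ge c2^{j/(\tau+1)}$ when $\gamma$ is mixed.
\item[(ii)] In the situation of {\rm(i)}, every mode with $k'\le0$ that is not a multiple of $\gamma_0$ satisfies $|\xi|+2^{-j_1}k\ge cq^{-\tau}$.
\item[(iii)] The long values of $q$ grow at least geometrically, and the sum of $|I_q|/q$ over the other values is finite.
\end{itemize}
\end{lemma}

\begin{proof}
Assume only that $q$ is large and $j_1=\max I_q\ge\sqrt q-1$. Take $\gamma_0\in\Gamma_{j_1}$ of degree $q$. It is pure by Definition~\ref{reldio}, and it is not in $\Gamma_{j_1+1}$. By the minimality of $q$, every mode proportional to $\gamma_0$ is an integer multiple of it. For any other pure mode, $q\xi-k\xi_0\in\Lambda^*\setminus\{0\}$, so $|\xi|+2^{-j_1}k\ge c/q$. This gives (i) and (ii) for pure modes. For mixed modes (i) is immediate. For (ii), subtract a multiple of $\gamma_0$ to get a mixed mode of degree between $1$ and $q$. This changes $\xi$ by at most $2^{-j_1}k$.

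By (i), $q_{j_1+1}\ge2q$. So the values of $q$ just considered grow geometrically. They include all large long values, and each of them that is not long contributes at most $q^{-1/2}$ to the sum in (iii). The remaining large indices $j$ satisfy $q_j>j^2$.
\end{proof}

\section{Elimination of the modes outside a cone}

\begin{lemma}\label{elim}
Let $\Sigma$ be a closed set, and suppose that all modes of $S=\{\gamma\in\Sigma\colon|\xi|>k\}$ have degree at least $m$. Let $0<\theta\le1/m$. Let $\phi$ be an integrable form supported in $\Sigma$ with
$$\eta:=\|\phi\|_{W+\theta|\cdot|}\le\theta m/20 .$$
Then \eqref{conj} has a solution with $h$ supported in $S$, $\psi$ supported in $\Sigma\setminus S$, $\|h\|_W\le\theta$ and $\|\psi\|_W\le2\eta$.
\end{lemma}

\begin{proof}
For a form $f$ supported in $\Sigma$, define
\begin{equation}\label{fix}
\begin{gathered}
h_\gamma=|\xi|^{-2}\sum_l\bar\xi_lf_{l,\gamma}\quad(\gamma\in S),\qquad h_\gamma=0\quad(\gamma\notin S),\\
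\psi=f-\db h,\qquad\Theta(f)=\phi\circ(\Id+h)-Dh\cdot\psi .
\end{gathered}
\end{equation}
On each mode, $f\mapsto\db h$ and $f\mapsto\psi$ are orthogonal projections in the index $l$. Hence $\|\psi\|_W\le\|f\|_W$, $\|h\|'_W\le2\|f\|_W$ and $\|h\|_W\le\|f\|_W/m$. By \eqref{basic}, on the ball $\|f\|_W\le2\eta$ the two terms of $\Theta$ have Lipschitz constants at most
$$\frac\eta m\sup_{t>0}te^{-0.9\theta t}\le\frac1{20}\qquad\text{and}\qquad8\eta\le\frac25 .$$
Since $\|\Theta(0)\|_W\le\eta$, the map $\Theta$ has a fixed point in this ball, which solves \eqref{conj}.

The form $\psi$ is integrable, and $\sum\bar\xi_l\psi_{l,\gamma}=0$ on $S$. Suppose that $\gamma\in S$ has least degree among the modes of $S$ with $\psi_\gamma\ne0$. Since $\Sigma\setminus S$ is closed, the bracket in \eqref{int} has no term of mode $\gamma$. Thus $\xi\wedge\psi_\gamma=0$, and so $\psi_\gamma=0$, a contradiction.
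\end{proof}

Let $\mathcal B_j(r,s)$ be the set of integrable forms supported in $\Gamma_j$ that have norm at most $1/40$ in the coordinates $(2^{-j}z,x/r,y/s)$.

Let $\phi$ be convergent and integrable. After a dilation of $z$, its norm for the weight $2|\xi|+k\log r$ tends to $0$ with $r$. Lemma~\ref{elim}, with $m=\theta=1$ and $W=|\xi|+k\log r$, shows that $\phi$ is equivalent to an element of some $\mathcal B_0(r,r)$.

Next let $\phi\in\mathcal B_j(r,s)$. In the coordinates $(2^{-j-1}z,x/r,y/s)$ we have $\|\phi\|\le1/20$, and $|\gamma|=2k$ on $\Gamma_j$. Lemma~\ref{elim}, with $m=q_j$, $\theta=1/q_j$ and $W=-2k/q_j$, gives an equivalent form
\begin{equation}\label{step}
\psi\in\mathcal B_{j+1}(re^{-4/q_j},se^{-4/q_j}).
\end{equation}
We call this the \emph{ordinary step} of index $j$.

\begin{prop}\label{brjuno}
Let $N$ be non-resonant, and let $\Sigma$ be a closed set of modes satisfying \eqref{B}. Every convergent integrable form supported in $\Sigma$ is equivalent to $0$. In particular, if $N$ satisfies \eqref{B}, it is rigid.
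\end{prop}

\begin{proof}
We work inside $\Sigma$ and make all the ordinary steps. Let $H_\nu=\Id+h_\nu$ be the successive maps, $j=j(\nu)$ their indices, and $(r_\nu,s_\nu)$ the radii reached after them. The field $h_\nu$ is supported in $\Gamma_0$, has only degrees $\ge q_j$, and has norm at most $2^{j+1}$ in the coordinates $(z,x/r_\nu,y/s_\nu)$.

Fix a small $\lambda>0$, and let
$$U_\nu(t)=\{|\zeta-\bar z|<t,\ |x|<t\lambda r_\nu,\ \max|y_\mu|<t\lambda s_\nu\}.$$
In the coordinates $(z,x/\lambda r_\nu,y/\lambda s_\nu)$, the $C^1$ distance from $H_\nu$ to the identity on $U_\nu(2)$ is at most
\begin{equation}\label{eps}
\e_\nu=K2^j(K\lambda)^{q_j}.
\end{equation}
By \eqref{E}, $\sum\e_\nu$ tends to $0$ with $\lambda$. The radii decrease, so for small $\lambda$ the map $H_{\nu'+1}\circ\dots\circ H_\nu$ sends $U_\nu(1)$ into $U_{\nu'}(2)$ whenever $\nu'<\nu$. Hence $H_1\circ\dots\circ H_\nu-\Id$ is bounded on $U_\nu(1)$, uniformly in $\nu$.

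Since $q_j\to\infty$, these compositions converge formally to a solution of \eqref{conj} with $\psi=0$. By \eqref{B} and \eqref{step} the radii are bounded below, so the limit is convergent.
\end{proof}

The normal bundles in \cite[Theorem 1.1]{GS} have constant diagonal factors of automorphy, so they are sums of elements of $\Pic^0(C)$. The Diophantine condition used there gives $\omega(q)\ge cq^{-K}$. Thus that theorem is a case of Proposition~\ref{brjuno}.

\section{Linearization beyond the Brjuno condition}

In this section we prove the following.

\begin{thm}\label{suff}
Let $L$ satisfy condition {\rm(b)} of Theorem~\ref{main}, and let $N$ be Diophantine relative to $L$. Then $N$ is rigid.
\end{thm}

Under these hypotheses $N$ is non-resonant and satisfies \eqref{E}. The main step is the next proposition.

\begin{prop}\label{cross}
Let $q$ be long and large enough, let $I_q=[j_0,j_1]$, and let $\phi\in\mathcal B_{j_0}(r,s)$. Then $\phi$ is equivalent either to $0$, or to an element of $\mathcal B_{j_1+1}(r',s')$ with
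$$\exp\big(-K\sqrt{q^{-1}\log q}\,\big)\le r'/r\le 1,\qquad 0<s'/s\le r'/r.$$
\end{prop}

Its proof occupies the next three subsections. Constants do not depend on $q$ or $\phi$, and $o(1)$ refers to $q\to\infty$. A quantity is \emph{moderate} if it is at most $e^{Kq}$. By \eqref{E}, $2^{j_1}$ is moderate. Let $\gamma_0$ be as in Lemma~\ref{arith}. After a unitary change of $z$, its frequency $\xi_0$ lies on the first axis. We put
$$u=e_{\xi_0}x^q,\qquad p=100(\tau+1).$$

\subsection{The resonant part}
Make the ordinary steps from $j_0$ until the index $i=j_0+\lceil p\log_2q\rceil\le j_1$ is reached. By Lemma~\ref{arith}(i),
\begin{equation}\label{low}
\text{every mode of $\Gamma_i$ of degree less than $q^6$ is a multiple of $\gamma_0$.}
\end{equation}
On these modes $\db_l=0$ for $l\ge2$, while $\db_1$ is injective. By \eqref{int} and induction on the degree, every integrable form $\phi$ supported in $\Gamma_i$ therefore satisfies
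\begin{equation}\label{lowperp}
\phi_2,\dots,\phi_n\ \text{have no terms of degree less than $q^6$.}
\end{equation}

Multiply both radii by $q^{-p/q}$, and dilate $x$ and $y$ so that both become $1$. So far the radii have been reduced by a factor $q^{-K/q}$ at worst. Separating the degrees below $q^6$, we write $\phi=\phi^0+\rho$, where
$$\phi^0=d\zeta_1\otimes Z,\qquad Z=\sum_{1\le m<q^5}u^m\Big(a_mx\pd_x+\sum_\mu g_{m\mu}y_\mu\pd_{y_\mu}+b_m\cdot\pd_z\Big),$$
and
\begin{equation}\label{sizes}
\sum|a_m|+\sum|g_{m\mu}|\le2^{-i}q^{-p},\qquad\sum|b_m|\le q^{-p},\qquad\|\rho\|_{q^{-6}|\cdot|}\le e^{-q^5}.
\end{equation}

For $i\le j\le j_1$, put $J=2^jq^{-p/2}$ and
$$\Delta(\gamma)=k+Jk',\qquad\Sigma_j=\{\gamma\in\Gamma_i\colon|\xi|\le2^{-j}\Delta(\gamma)\}.$$
The set $\Sigma_j$ is closed and contains the multiples of $\gamma_0$. For $d=1$ it is $\Gamma_j$. We claim that
\begin{align}
3|\xi|&\ge2^{-j}k+q^{-p/2}(|k'|+1)&&\text{on }\Gamma_i\setminus\Sigma_j,\label{out}\\
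4\Delta&\ge k+J(|k'|+1)&&\text{on }\Sigma_j\setminus\Z\gamma_0.\label{in}
\end{align}
Both are clear if $k'\ge1$. If $k'\in\{-1,0\}$, Lemma~\ref{arith}(ii) gives $|\xi|+2^{-j}k\ge cq^{-\tau}$. Outside $\Sigma_j$ we also have $|\xi|>2^{-j}k-q^{-p/2}$. Hence $q^{-p/2}=o(|\xi|)$, which gives \eqref{out}. In $\Sigma_j$ we have $|\xi|\le2^{-j}k$. Hence $J=o(k)$, which gives \eqref{in}.

The next lemma narrows the cone without loss of radius, as far as the coefficients $a_m$ allow.

\begin{lemma}\label{narrow}
Let $t\ge0$ and $i\le j\le j_1$ satisfy $\sum|a_m|e^{-mt}\le2^{-j}/40$. Then $\phi$ is equivalent to a form $\phi^0+\tilde\rho$ supported in $\Sigma_j$. In the coordinates $(z,e^{t/q}v)$, both $\tilde\rho$ and the conjugating field have norm at most $e^{Kq-q^5}$.
\end{lemma}

\begin{proof}
We use \eqref{fix} with $\Sigma=\Gamma_i$ and $S=\Gamma_i\setminus\Sigma_j$. By \eqref{out}, a field $h$ supported in $S$ satisfies
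$$\|h\|\le3q^{p/2}\|\db h\|,\qquad\|h\|'\le6\cdot2^j\|\db h\|.$$
Thus $\|D\phi^0\cdot h\|\le Kq^{6-p/2}\|\db h\|$. In $Dh\cdot\phi^0$, the norm of a monomial of $h$ is multiplied by at most
$$q^{-p}|\xi|+2k\cdot2^{-j}/40+q^{-p}(|k'|+1)\le|\xi|/4.$$
Hence $\|[\phi^0,h]\|\le\frac12\|\db h\|$.

If $\rho=0$, then $f=\phi^0$ is a fixed point of $\Theta$. The differential of $\Theta$ there is $f\mapsto-[\phi^0,h]$, which has norm at most $1/2$. By \eqref{basic}, $\Theta$ is holomorphic and bounded as a function of $(f-\phi^0,\rho)$ on a ball of radius $e^{-Kq}$, with $\rho$ normed as in \eqref{sizes}. By the Cauchy inequalities and the contraction principle, for our $\rho$ there is a fixed point within $e^{Kq-q^5}$ of $\phi^0$. The last paragraph of the proof of Lemma~\ref{elim} shows that $\psi$ is supported in $\Sigma_j$.
\end{proof}

Put
$$\mathfrak m(t)=\max_m|a_m|e^{-mt},\qquad\ell=p\log q,\qquad T=4\sqrt{j_1\ell}\le K\sqrt{q\log q}.$$
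We distinguish two cases, according to the size of $\mathfrak m(T)$.

\subsection{The case of rapid decay}
Suppose that $\mathfrak m(T)\le2^{-j_1}q^p$. At $t=T+2\ell$ we have $\sum|a_m|e^{-mt}\le2^{1-j_1}q^{-p}$. Apply Lemma~\ref{narrow} with this $t$ and with $j=j_1$. We work in its coordinates and keep the names of the coefficients.

We first remove the terms $g_\mu=\sum_m g_{m\mu}u^m$. On power series in $u$, the field $\db_1+Z$ acts as $\xi_{0,1}(1+f(u))\,u\,d/du$, where the coefficients of $f$ have $\ell^1$ norm $O(q^{-p})$. So there are series $G_\mu(u)$ without constant term such that
$$(\db_1+Z)G_\mu=g_\mu,\qquad\sum_{m,\mu}m|G_{m\mu}|\le\frac{2q^{-p}}{|\xi_0|}\le Jq^{-p/2}.$$
The substitution $y_\mu\mapsto y_\mu e^{G_\mu}$ deletes the $g_\mu$ from $Z$. It replaces a monomial $E$ of $\tilde\rho$ by
$$e^{Q_2G_2+\dots+Q_dG_d}\Big(E-\sum_\mu(EG_\mu)\,y_\mu\pd_{y_\mu}\Big).$$
The exponential equals $1$ for pure modes. For mixed modes $|Q_2|+\dots+|Q_d|\le|k'|+2$, so by \eqref{in} its norm is at most $e^{\Delta/q}$. The second factor has norm at most $e^{Kq}\|E\|$. Hence the new remainder is supported in $\Sigma_{j_1}$ and has norm at most $e^{Kq-q^5}$ for the weight $-\Delta/q$.

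In the coordinate $2^{-j_1-1}z$, the whole new form has norm $O(q^{-p})$ for that weight, and $|\gamma|\le8\Delta$ on $\Sigma_{j_1}$. Apply Lemma~\ref{elim} with $m=q$, $\theta=1/q$ and $W=-9\Delta/q$. This weight amounts to multiplying the radii of $x$ and $y$ by $e^{-9/q}$ and $e^{-9(1+J)/q}$. We obtain the second alternative of Proposition~\ref{cross}.

\subsection{The case of a dominant monomial}
Suppose that $\mathfrak m(T)>2^{-j_1}q^p$. We show that $\phi$ is equivalent to $0$.

The function $\log\mathfrak m$ is convex and piecewise linear, with negative integer slopes. It decreases by less than $j_1$ on $[0,T]$. On $[T/2,T]$ its slopes are therefore at most $2j_1/T$ in modulus, so it is linear on a subinterval of length at least $T^2/4j_1=4\ell$. Let $t$ be the midpoint of this subinterval and $-m$ the slope. Then $m\le q$ and
$$|a_{m'}|e^{-m't}\le q^{-p|m'-m|}\,\mathfrak m(t)\quad\text{for all }m'.$$
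Define $j$ by $1/200<2^j\mathfrak m(t)\le1/100$. Then $j\ge i$ by \eqref{sizes}, and $2^{j-j_1}\le q^{-p}$. Apply Lemma~\ref{narrow}, and write $\rho$ again for the remainder.

Put $\gamma_*=m\gamma_0$, $q_*=mq\le q^2$ and $X=u^mx\pd_x$. From the coordinates of Lemma~\ref{narrow}, pass to $(2^{-j}z,e^{1/q_*}x,e^{(1+J)/q_*}y)$. In the rest of this subsection all modes belong to $\Sigma_j$, and frequencies are measured in the new coordinates. Thus
$$|\xi|\le\Delta,\qquad|\gamma|\le8\Delta,\qquad|\xi_0|\le q^{1-p}.$$
We have $Z=\tilde aX+Z'+Z''$, where $Z''$ collects the $\pd_y$ components and
$$a:=|\tilde a|\in[10^{-3},1],\quad\|Z'\|'_{\Delta/q_*}\le Kq^{6-p},\quad\|Z''\|'_{\Delta/q_*}\le2^j,\quad\|\rho\|_{\Delta/q_*}\le e^{Kq-q^5}.$$
We use the following weights, which have a corner along $|\xi|=a\Delta$:
$$W_\theta=\frac1{4q_*}\max(a\Delta,\,2|\xi|-a\Delta)+\theta\Delta,\qquad0\le\theta\le q^{-3}.$$
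They are subadditive because $\Delta$ is additive, and $0\le W_\theta\le3\Delta/4q_*$ on $\Sigma_j$.

On pure modes $\Delta=k$. Call a pure mode \emph{inner} if $|\xi|\le ak$, and \emph{outer} otherwise. The multiples of $\gamma_0$ are inner, and a sum of inner modes is inner. Let $\mathcal H$ be the space of pure fields with no term proportional to $X$. Define a projection $P$ on pure forms as follows:
\begin{itemize}
\item on an outer mode, $P$ is the orthogonal projection onto $\C\xi$ in the index $l$;
\item on $u^mE$, where $E\in\mathcal H$ is a monomial of inner mode, $P$ keeps the $d\zeta_1$ component;
\item $P$ annihilates all other terms.
\end{itemize}
The projection $P$ has norm at most $1$ and commutes with each $\db_l$.

\begin{lemma}\label{linear}
Suppose that $\|\rho\|'_{W_\theta}\le e^{-q^3}$, and let $Ah=\db h+[\phi^0+\rho\pu,h]$. Then $PA$ is an isomorphism from $\mathcal H$, with the norm $\|\cdot\|'_{W_\theta}$, onto the range of $P$, with the norm $\|\cdot\|_{W_\theta}$. The norm of its inverse is moderate.
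\end{lemma}

\begin{proof}
Let $E\in\mathcal H$ be a monomial of mode $\gamma$. Put $\hat k=k-q_*$ if $E$ is along $\pd_x$, and $\hat k=k$ otherwise. By \eqref{low} and the definition of $\mathcal H$, $\hat k$ is a non-zero integer. Hence $|\hat k|\ge k/2q_*$. Let
$$A_0E=\xi\otimes E+\tilde a\hat k\,d\zeta_1\otimes u^mE.$$
Let $A_1E$ be the first of these two terms if $\gamma$ is outer, and the second if $\gamma$ is inner. Then $A_1$ is an isomorphism onto the range of $P$, with inverse of norm at most $Kq_*$. Monomials that differ in mode or in type are sent to terms that differ in the same way. We claim that
\begin{equation}\label{dom}
\|PA_0E-A_1E\|_{W_\theta}\le e^{-a/8}\|A_1E\|_{W_\theta}.
\end{equation}

Let $\gamma$ be outer. Then $k\ge q^6$, so $a|\hat k|\le ak<|\xi|$. The second term of $A_0E$ is annihilated by $P$ unless $\gamma+\gamma_*$ is outer. In that case $W_\theta(\gamma+\gamma_*)-W_\theta(\gamma)=-a/4+o(1)$, which gives \eqref{dom}.

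Let $\gamma$ be inner. Then $W_\theta(\gamma+\gamma_*)-W_\theta(\gamma)\ge a/4$, and it suffices to check that $|\xi|\le(1+o(1))a|\hat k|$. If $k\ge q^6$, this follows from $|\xi|\le ak$. If $k<q^6$, then $|\xi|\le q^{6-p}$ by \eqref{low}. This proves \eqref{dom}.

The norms are of $\ell^1$ type, so \eqref{dom} and a Neumann series show that $PA_0$ is an isomorphism with inverse of norm at most $Kq_*$. The operator $PA_0$ acts separately on the $\pd_z$, $\pd_x$ and $\pd_y$ components. The same bound therefore holds if we multiply the $\pd_y$ components by $2^{-j}q^{-p}$ in both norms.

For these modified norms, $A-A_0=O(q^{6-p})$. Indeed, $[X,E]-\hat ku^mE$ is non-zero only for horizontal $E$, and it has a factor $m|\xi_0|$. The contribution of $Z'$ is $O(q^{6-p})$. For pure $h$, the bracket $[Z'',h]$ has only $\pd_y$ components and does not depend on the $\pd_y$ components of $h$, so its contribution is $O(q^{-p})$. That of $\rho\pu$ is at most $e^{Kq-q^3}$. A second Neumann series completes the proof, since the modified norms differ from the original ones by a moderate factor.
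\end{proof}

No lower bound on $|\xi|$ was used in this lemma.

\begin{lemma}\label{line}
The form $\phi=\phi^0+\rho$ is equivalent to a pure form all of whose frequencies lie in $\C\xi_0$.
\end{lemma}

\begin{proof}
We use Newton's method to achieve $P\rho\pu=0$ and $\rho\mi=0$. Consider any integrable $\phi=\phi^0+\rho$ with $\|\rho\|'_{W_\theta}\le e^{-q^3}$, and put
$$\e=\|P\rho\pu\|_{W_\theta}+\|\rho\mi\|_{W_\theta}.$$
Let $0<\delta<\theta$. We write $O(\e^b)$ for a quantity whose norm is at most $(e^q/\delta)^K\e^b$ after $\theta$ has been lowered by a fixed fraction of $\delta$. This notation absorbs derivatives and powers of $|\gamma|$. We lower $\theta$ a bounded number of times, by $\delta$ in all. We assume that $(e^q/\delta)^K\e\le1$ for a sufficiently large $K$.

For $l\ge2$ we have $\phi^0_l=0$ and $\db_l\phi^0=0$. The pure part of \eqref{int} therefore reads
$$A\phi_l\pu=\db_l\rho\pu-[\rho\mi,\rho_l\mi]\pu .$$
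By \eqref{lowperp}, $\phi_l\pu\in\mathcal H$. Apply $P$, which commutes with $\db_l$, and use Lemma~\ref{linear}. This gives the key estimate
\begin{equation}\label{key}
\phi_l=O(\e),\qquad l\ge2.
\end{equation}

Define $h=h\pu+h\mi$, with $h\pu\in\mathcal H$, by
$$PAh\pu=P\rho\pu,\qquad h\mi_\gamma=|\xi_\perp|^{-2}\sum_{l\ge2}\bar\xi_l\rho\mi_{l,\gamma},\qquad\xi_\perp=(\xi_2,\dots,\xi_n).$$
On mixed modes $|\xi_\perp|\ge(|\gamma|+2q)^{-\tau}$ by \eqref{D}. Hence $h=O(\e)$. By \eqref{basic}, the form $\psi$ defined by \eqref{conj} satisfies
$$\psi=\phi-\db h-[\phi,h]+O(\e^2).$$
In particular $\psi-\phi=O(\e)$ and $P(\psi\pu-\phi^0)=O(\e^2)$.

Let $l,l'\ge2$. By \eqref{key}, $\psi_l=\phi_l-\db_lh+O(\e^2)=O(\e)$. Thus the series with coefficients $\sum_{l\ge2}\bar\xi_l\psi\mi_{l,\gamma}$ is $O(\e^2)$. The integrability of $\psi$ gives $\db_l\psi_{l'}-\db_{l'}\psi_l=O(\e^2)$. Dividing by $|\xi_\perp|$, we get $\psi_l\mi=O(\e^2)$. Integrability also gives
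$$\db_l\psi_1\mi=\db_1\psi_l\mi+[\psi_1\pu,\psi_l\mi]+[\psi_1\mi,\psi_l]\mi=O(\e^2),$$
so $\psi_1\mi=O(\e^2)$. The error of $\psi$ for the weight $W_{\theta-\delta}$ is therefore at most $(e^q/\delta)^K\e^2$.

We start from $\theta=q^{-3}$, where $\e\le\|\rho\|'_{W_\theta}\le e^{-q^4}$, and iterate with $\delta_\nu=2^{-\nu-2}q^{-3}$, $\nu\ge0$. For large $q$ the errors satisfy $\e_\nu\le\exp(-q^4(3/2)^\nu)$, and the bound $\|\rho\|'_{W_\theta}\le e^{-q^3}$ persists. By \eqref{basic}, the forms and the composed maps converge for the weight $W_0$.

The limit form $\psi$ is pure. By \eqref{key}, $\psi_l=0$ for $l\ge2$. Then \eqref{int} gives $\db_l\psi=0$ for $l\ge2$, as required.
\end{proof}

We now use the hypothesis $\spn L\ge2$, in the original coordinate $z$. The frequencies of the form given by Lemma~\ref{line} are non-zero elements of the group
$$\mathcal G=(\Z\alpha_1+\Lambda^*)\cap\C\xi_0.$$
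Let $\Lambda_0=\Lambda^*\cap\C\xi_0$. Since $\mathcal G/\Lambda_0$ embeds in $\Z$, the subgroup $\Lambda_0+\Z\xi_0$ has finite index in $\mathcal G$. If $\xi_0$ were in the real span of $\Lambda_0$, then $L^q$ would lie in a closed subgroup of $\Pic^0(C)$ tangent to $\C\xi_0$, and we would have $\spn L\le1$. Hence $\mathcal G$ is discrete. The closed set of pure modes with frequency in $\mathcal G$ thus satisfies \eqref{B}, and Proposition~\ref{brjuno} shows that $\phi$ is equivalent to $0$. This proves Proposition~\ref{cross}.

\subsection{Proof of Theorem~\ref{suff}}
By Lemma~\ref{dict}, it suffices to show that a form $\phi\in\mathcal B_0(r,r)$ is equivalent to $0$. We cross each $I_q$ with $q$ long and large by Proposition~\ref{cross}, and make ordinary steps at all other indices. If a dominant monomial ever occurs, we are done.

Otherwise we get a sequence of maps $H_\nu$ and radii $(r_\nu,s_\nu)$, with $r_\nu$ and $s_\nu/r_\nu$ non-increasing. By Lemma~\ref{arith}(iii), $\inf r_\nu>0$. Besides ordinary steps, each crossing uses three maps, to which we assign the index $j_1$. They satisfy \eqref{eps} too. For $y_\mu\mapsto y_\mu e^{G_\mu}$ this holds because $G_\mu$ has norm at most $2^{j_1}$ and only degrees $\ge q$. As in Proposition~\ref{brjuno}, the maps $\Phi_\nu=H_1\circ\dots\circ H_\nu$ converge formally to a formal linearization $\hat\Phi$, and $\Phi_\nu-\Id$ is uniformly bounded on $U_\nu(1)$. If $d=1$ the proof is complete.

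If $d\ge2$, then $s_\nu$ may tend to $0$, but $\iota=\hat\Phi|_{y=0}$ still converges. Consider the successive images of $\{y=0\}\cap U_\nu(1)$ under $H_\nu,\dots,H_1$, each in the coordinates used for \eqref{eps}. Their tangent spaces are graphs over the $(z,\zeta,x)$ space with slope $O(\sum\e_{\nu'})$. Indeed, $H_{\nu'}$ changes a small slope by $O(\e_{\nu'})$, and the change from the coordinates of $U_{\nu'}$ to those of $U_{\nu'-1}$ does not increase it. So $\pd_y$ is a frame of their normal bundles. In this frame $H_{\nu'}$ acts by a matrix $I+O(\e_{\nu'})$, a statement unaffected by dilation of $y$. The products of these matrices are uniformly bounded. Hence the matrix $B(z,\zeta,x)$ by which $\hat\Phi$ acts on the normal bundle of $\{y=0\}$ converges.

Let $\Psi=\iota(z,\zeta,x)+(0,0,0,By)$. It is a convergent map of the form $\Id+h$. The formal map $\Psi^{-1}\circ\hat\Phi$ is the identity on $\{y=0\}$ and on its normal bundle, so all its modes have $k'\ge1$. The same then holds for the transform of $\phi$ by $\Psi$. The modes with $k'\ge1$ are mixed, so they form a closed set satisfying \eqref{B}. Proposition~\ref{brjuno} finishes the proof.\qed

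\section{Non-linearizable neighborhoods}

\subsection{Necessity of the exponential condition}

\begin{prop}\label{necE}
If $L$ is torsion, then $N$ is not rigid. If $L$ is non-torsion and violates \eqref{E}, then $L$ is not rigid.
\end{prop}

\begin{proof}
If $L^q$ is trivial, the form $d\zeta_1\otimes x^q\pd_{z_1}$ is integrable. A linearization would give a first integral $z_1+f$ with $f$ invariant and $f=O(|v|)$. The coefficient $f_q$ of $x^q$ in $f$ would be periodic and satisfy $\db_1f_q=-1$, which is impossible.

In the second case, choose $k_1<k_2<\cdots$ with $\dist(k_\nu\alpha_1,\Lambda^*)\le\nu^{-2k_\nu}$. Let $g(v)=\sum g_kv^k=\sum\nu^{k_\nu}v^{k_\nu}$ and $\chi(\lambda)=e_{-\alpha_1}(\lambda,\bar\lambda)$. The series $g$ diverges, but $c_\lambda(v)=g(v)-g(\chi(\lambda)v)$ satisfies $|c_\lambda|\le K|\lambda||v|$ on the unit disc. The maps
$$(z,v)\mapsto(z+\lambda+c_\lambda(v)(1,0,\dots,0),\ \chi(\lambda)v)$$
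define an action of $\Lambda$ that is free and proper for small $|v|$. The quotient is a neighborhood with normal bundle $L$.

A linearization would give a convergent series $z_1+\sum_{k\ge1} f_k(z)v^k$ to which the action of $\lambda$ adds $\lambda_1$. By induction on $k$, $f_k-g_k$ is a holomorphic section of $L^{-k}$, hence zero. This contradicts the divergence of $g$.
\end{proof}

\subsection{Necessity of the Brjuno condition when $\spn L=1$}

\begin{prop}\label{necB}
If $\spn L=1$ and $L$ violates \eqref{B}, then $L$ is not rigid.
\end{prop}

Here $d=1$. We may assume that the closure of the powers of $L$ is tangent to the first axis. All sufficiently small frequencies then lie on that axis. In particular this holds for $\xi_0$ when $q$ is long and large.

We consider forms $d\zeta_1\otimes\beta v\pd_v$ with all frequencies on the first axis. They are integrable, and $\beta$ depends only on $(z_1,\zeta_1,v)$. We drop the index $1$. There is a unique invariant formal first integral $w_\beta=v+\sum_{k\ge2}w_{\beta,k}v^k$. Let $R(\beta)$ be its radius of convergence, the coefficients being measured in the sup norm on $\zeta=\bar z$. Let $\mathcal V_j(r)$ be the set of those $\beta$ whose form is in $\mathcal B_j(r)$, and put
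$$R_j=\inf\{R(\beta)\colon\beta\in\mathcal V_j(1)\}.$$
Then $R_j\le R_{j+1}$, and the infimum over $\mathcal V_j(r)$ is $rR_j$.

We use the following form of the Ahlfors--Bers theorem~\cite{AB}. Let $\mu$ be supported in $|v|\le r_0$, small in $L^\infty$, and holomorphic in some parameters. The equation $\pd_{\bar v}F=\mu\,\pd_vF$ has a quasiconformal solution on $\C$, unique up to affine maps. The solution $F=v+O(1/v)$ is holomorphic in the parameters and satisfies $|F-v|\le Kr_0\|\mu\|_\infty$.

\begin{lemma}\label{surgery}
If $q$ is long and large and $I_q=[j_0,j_1]$, then
$$R_{j_0}\le\big(Kq2^{-|I_q|}\big)^{1/q}\min(1,R_{j_1+1}).$$
\end{lemma}

\begin{proof}
Let $\beta\in\mathcal V_{j_1+1}(e^{16/q})$, and call its fiber variable $w$. Its modes satisfy $|\xi|\le k|\xi_0|/q$, and $k\ge c2^{j_1}/q$ by Lemma~\ref{arith}(i). Hence
\begin{equation}\label{beta}
|\beta|\le\delta:=\exp(-c2^{j_1}/q^2)\quad\text{for }|\zeta-\bar z|\le10/|\xi_0|,\ |w|^q\le100.
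\end{equation}
Since $q\le(j_1+1)^2$, $\delta$ is smaller than any power of $2^{-j_1}$. We call a quantity \emph{negligible} if it is $O(2^{Kj_1}\delta)$. Below, domains are shrunk by margins at least $2^{-Kj_1}$, so derivatives of negligible holomorphic functions are negligible.

We work on $|\zeta-\bar z|<2/|\xi_0|$, $|u|\le2^{4j_1}$, where $u=e_{\xi_0}v^q$. On $\RE u<3/4$, use the coordinate $w=v(1-u)^{-1/q}$. It satisfies
$$e_{\xi_0}w^q=U:=u/(1-u),\qquad|U|\le5.$$
The field $\pd_\zeta$ of the coordinates $(z,\zeta,w)$ is
$$Y_0=\pd_\zeta-q^{-1}\xi_0\,u\,v\pd_v,$$
which is entire in $v$. The field $Y_1=\pd_\zeta+\beta w\pd_w$ of the same coordinates is defined on $\RE u<3/4$, and $Y_1-Y_0$ is negligible. We shall glue $Y_1$ to $Y_0$.

On the strip $1/4<\RE u<3/4$ we have $1/5\le|U|\le5$, and $U$ is not a negative real number. So $t=\xi_0^{-1}\log U$ is well defined, with $|t|\le5/|\xi_0|$ and $Y_0t=1$. From a point of the strip, follow $Y_0$ for the time $-t$ and then $Y_1$ for the time $t$, in the coordinates $(z,\zeta,w)$. By \eqref{beta} this defines a holomorphic $\Lambda$-equivariant map $\Psi$. It fixes $(z,\zeta)$, is negligibly close to the identity, and sends $Y_0$ to $Y_1$.

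Use the fiber coordinate $\tilde v=e_{\xi_0/q}v$, so that $u=\tilde v^q$ and $\Lambda$ acts on $\tilde v$ by $q$th roots of unity. Fix a smooth function $\chi$ equal to $0$ on $(-\infty,0.4]$ and to $1$ on $[0.6,\infty)$. On $\RE u<3/4$, put
$$G=\tilde v+\chi(\RE u)(\Psi-\tilde v).$$
Let $\mu$ be the Beltrami coefficient of $G$ in $\tilde v$ on $\{\RE u<3/4,\ |u|\le2^{3j_1}\}$, extended by $0$. It is negligible and holomorphic in $(z,\zeta)$, and it vanishes outside $0.4\le\RE u\le0.6$. Let $F$ be the solution of the Beltrami equation normalized by $F=\tilde v+O(\tilde v^2)$ at $0$. It is holomorphic in $(z,\zeta)$ and negligibly close to the identity on our domain. By uniqueness it is equivariant.

For $|u|<2^{2j_1}$, the map $F\circ G^{-1}$ is holomorphic in all variables on $\RE u<0.7$, and $F$ is holomorphic on $\RE u>0.6$. Since $G=\Psi$ on the overlap, the fields $(F\circ G^{-1})_*Y_1$ and $F_*Y_0$ agree. They define an invariant holomorphic field $\pd_\zeta+bv\pd_v$ on
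$$|\zeta-\bar z|\le1/|\xi_0|,\qquad|v|^q\le2^{j_1},$$
where $b=O(v)$ and $b+\xi_0u/q$ is negligible.

Let $r^q=c2^{j_1-j_0}/q$. Apply Lemma~\ref{elim} in the coordinates $(2^{-j_0}z,v/r)$, with $m=1$, $\theta=1/q$ and $W=|\xi|/q$. The term $\xi_0u/q$ contributes $O(c/q)$ to $\eta$, and the rest of $b$ contributes a negligible amount by the Cauchy inequalities. So the lemma applies for small $c$. Its iteration preserves our class of forms. We get $\tilde\beta\in\mathcal V_{j_0}(r)$, conjugate to $b$ by a map $H\colon v\mapsto v(1+O(1/q))$ defined on $|v|\le r$.

By uniqueness of formal first integrals,
$$w_b=w_{\tilde\beta}\circ H^{-1},\qquad w_\beta=w_b\circ F\circ G^{-1}\circ v(w).$$
On $\zeta=\bar z$, the map $H^{-1}$ is holomorphic for $|v|^q\le2$, and $F\circ G^{-1}\circ v(w)$ is holomorphic for $|w|^q\le1/4$, with values in $|v|^q\le1$. Both multiply moduli by at most $e^{K/q}$. Hence, if $R(\beta)<4^{-1/q}$, then $R(\tilde\beta)\le e^{K/q}R(\beta)$. For $\beta=0$ we have $w_b=v(1-u)^{-1/q}$, so $R(\tilde\beta)\le e^{K/q}$. Together these give $rR_{j_0}\le e^{K/q}\min(1,R_{j_1+1})$.
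\end{proof}

\begin{proof}[Proof of Proposition~\ref{necB}]
By Lemma~\ref{arith}(iii), the sum of $|I_q|/q$ over the long $q$ diverges, while that of $q^{-1}\log(Kq)$ converges. Lemma~\ref{surgery} then gives $R_0=0$.

Suppose that $L$ is rigid. Then $R(\beta)>0$ for all $\beta$ in the Banach space of which $\mathcal V_0(1)$ is a ball. Each $w_{\beta,k}$ is a continuous polynomial in $\beta$ of degree less than $k$. By Baire's theorem, the bounds $\sup|w_{\beta,k}|\le K^k$ hold for all $k$ on some ball. Bernstein's inequality, applied on the complex lines through its center, gives such bounds on $\mathcal V_0(1)$. Thus $R_0>0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The torsion case is in Proposition~\ref{necE}. Let $L$ be non-torsion, and let $N$ be Diophantine relative to $L$; this includes $N=L$. If (a) holds, then $N$ satisfies \eqref{B} and is rigid by Proposition~\ref{brjuno}. If (b) holds, then $N$ is rigid by Theorem~\ref{suff}.

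If neither holds, $L$ is not rigid by Propositions~\ref{necE} and~\ref{necB}. By Lemma~\ref{dict}, some convergent integrable form in $(z,\zeta,x)$ is not equivalent to $0$. The ordinary steps show that it has a formal linearization, which must diverge. Regarded as a form for $N$, it has the same unique formal linearization. Hence $N$ is not rigid.\qed

\subsection{Two examples}

\begin{exmp}\label{ex1}
Let $n\ge2$. Take two $\C$-independent vectors in a basis of $\Lambda^*$, and let $\lambda^*_\nu$ alternate between them. Put
$$n_1=2,\qquad n_{\nu+1}=2^{n_\nu},\qquad\alpha_1=\sum_\nu\lambda^*_\nu/n_\nu .$$
Modulo $\Lambda^*$ we have $n_\nu\alpha_1=n_\nu2^{-n_\nu}(\lambda^*_{\nu+1}+o(1))$. Hence \eqref{B} fails and $\spn L\ge2$. The partial sum of index $\nu+1$ has order exactly $n_{\nu+1}$ in $\C^n/\Lambda^*$. So, for large $\nu$ and $n_\nu\le k<n_{\nu+1}$, we have $\dist(k\alpha_1,\Lambda^*)\ge c/n_{\nu+1}\ge c2^{-k}$. Thus (b) holds. The bundle $L$ and almost all $L\oplus L_2\oplus\dots\oplus L_d$ are rigid, and none of them satisfies \eqref{B}.
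\end{exmp}

\begin{exmp}\label{ex2}
Let $\vartheta>0$ be an irrational number whose continued fraction denominators satisfy $\log n_{\nu+1}\sim n_\nu$. It is not a Brjuno number, so some germ of $(\C,0)$ with multiplier $e^{-2\pi i\vartheta}$ is not linearizable~\cite{Yo}. By \cite{PY}, that germ is the holonomy of a holomorphic vector field $V$ on $(\C^2,0)$ with linear part $x_1\pd_{x_1}-\vartheta x_2\pd_{x_2}$. The formal linearization of $V$ therefore diverges.

Take $\alpha_2=-\vartheta\alpha_1$. In the coordinates $x_\mu=e_{\alpha_\mu}v_\mu$, the commuting fields $\db_l+\alpha_{1,l}V$ define a neighborhood with normal bundle $N=L_1\oplus L_2$. Its formal linearization is that of $V$. The frequencies are $(Q_1-\vartheta Q_2)\alpha_1+\lambda^*$ with $\lambda^*\in\Lambda^*$. For $\alpha_1\neq0$, those with $\lambda^*=0$ have an exponential lower bound. By the Borel--Cantelli lemma, the others have a polynomial lower bound for almost every $\alpha_1$. Also, for almost every $\alpha_1$, the pair $(L_1,L_2)$ generates a dense subgroup of $\Pic^0(C)^2$. Such an $N$ satisfies \eqref{E} and is not rigid. So in higher codimension condition \eqref{E} alone does not suffice, even when the closure is as large as possible.
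\end{exmp}

\end{document}
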